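# A logarithmic lower bound on coarsening for the Cahn–Hilliard equation in one space dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the one-dimensional Cahn–Hilliard equation with random initial data coarsen. For bounded independent fluctuations around the symmetric mixture, the expected energy per unit length at a large time $T$ is at most $C/\log T$. The constant is universal, and the bound holds in every system larger than the diffusion length $T^{1/2}$. This is the rate predicted by Langer and by Kawasaki and Ohta. The estimate passes through spinodal decomposition and arbitrarily many collisions of layers. It follows from a deterministic criterion, under which the rate is optimal: the primitive of the initial data should oscillate like a random walk on scales slightly below $T^{1/2}$.

## 1 Introduction

A quenched binary mixture first separates into domains of nearly pure phase and then *coarsens*: small domains disappear and the typical domain size grows. The basic model is the Cahn–Hilliard equation
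$$u_t=\mu_{xx},\qquad \mu:=-u_{xx}+G'(u),\tag{1.1}$$
which we consider on a torus of length $\Lambda$. It conserves mass and dissipates energy:
$$E(u):=\int_0^\Lambda e\,dx,\qquad e:=\tfrac12u_x^2+G(u),\qquad \frac{d}{dt}E(u)=-\int_0^\Lambda\mu_x^2\,dx .\tag{1.2}$$
Each transition layer costs a fixed amount of energy, so $\Lambda/E$ measures the mean domain size. Neighboring layers attract each other with a force that is exponentially small in their distance. This led Langer [L] and Kawasaki and Ohta [KaO] to predict, for typical initial data, the law
$$E(u(t))/\Lambda\sim 1/\log t .\tag{1.3}$$

The theory of metastability confirms one aspect of this picture: well-separated layers wait for an exponentially long time. Scholtes and Westdickenberg [SW] proved this for data at order-one distance from the slow manifold, with the longer-term aim of following solutions through collisions. Here we address the converse aspect of (1.3). We show that by time $t$ the collisions *have taken place*, and that at most $C\Lambda/\log t$ of the energy is left.

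No such statement holds for all data, since (1.1) has periodic steady states of every sufficiently large period. A proof must therefore use some property of typical data, and it must carry this property through an unbounded number of collisions.

The property that we use is the roughness of the mass distribution. The primitive $U$ of random data looks like a random walk, whereas the primitive of a periodic steady state is affine up to a bounded error. We show that on large scales $U$ solves a *backward* diffusion equation whose coefficient measures the force between neighboring layers. Backward diffusion cannot remove the oscillations of $U$. Wherever the force is not small it amplifies them exponentially, which the energy bound forbids. Hence the force is algebraically small in time, and the layers are logarithmically far apart. Individual collisions never have to be resolved.

The main obstacle is the lack of a maximum principle. Where $|u|>1$ the diffusion is forward, and such *overshoot* could erase the oscillations. We control it by an exact identity for $e^{\pm U}$ and a minimum principle for the time-averaged force.

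### 1.1 Setting and main result

We take
$$G(u)=\tfrac12(1-u^2)^2,$$
for which the kink is $\tanh x$. Solutions for $\frac14(1-u^2)^2$ are converted to this normalization by $(x,t)\mapsto(\sqrt2x,4t)$. Smooth initial data generate a unique global smooth solution; see [EZ]. We regard functions on the torus as $\Lambda$-periodic functions on $\mathbb R$ and write $\operatorname{avg}f:=\Lambda^{-1}\int_0^\Lambda f\,dx$.

The following definition involves a small universal exponent $\theta>0$, which is fixed in section 2.

**Definition 1.1.** A point $x$ is *$T$-rough* for $u_0$ if there are a primitive $U_0$ of $u_0$ and disjoint open intervals $I_1<\dots<I_n$ in $(x,x+T^{1/2-\theta})$ such that
$$n\ge T^{11\theta}\qquad\text{and}\qquad(-1)^i\int_{I_i}U_0\,dy> T^{3/4-50\theta}\quad\text{for all }i.$$
We denote by $\omega_T$ the fraction of the torus that is not $T$-rough.

The exponent $3/4$ reflects the area of a random walk excursion of length $T^{1/2}$. Our main result is the following.

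**Theorem 1.2.** *There are universal constants $C$ and $T_0$ with the following property. Let $T\ge T_0$ and $\Lambda>0$, and let $u_0$ be smooth with*
$$|u_0|\le1,\qquad E(u_0)\le\Lambda\log T.\tag{1.4}$$
*Then the solution of (1.1) satisfies*
$$\frac{E(u(T))}{\Lambda}\le\frac{C}{\log T}+C\omega_T\tag{1.5}$$
*and*
$$\frac1T\int_0^T\operatorname{avg}\min\{1,|\mu|\}\,dt\le T^{-\theta/3}+\omega_T.\tag{1.6}$$

For random data, almost the whole torus is rough.

**Corollary 1.3.** *Let $\eta\in C_c^\infty(\mathbb R)$ with $\int\eta\ne0$, and let $\Lambda\in\mathbb N$. Let $\xi_1,\dots,\xi_\Lambda$ be independent, identically distributed, bounded random variables with mean zero and positive variance, extended periodically. Suppose that*
$$u_0(x):=\sum_{j\in\mathbb Z}\xi_j\,\eta(x-j)$$
*satisfies $|u_0|\le1$ almost surely. Then there is $T_1$, depending only on $\eta$ and the law of $\xi_1$, such that*
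$$\mathbb E\Big[\frac{E(u(T))}{\Lambda}\Big]\le\frac{C}{\log T}\qquad\text{for all }T_1\le T\le\Lambda^2 .$$
*The constant $C$ is universal.*

The amplitude may be arbitrarily small, so the corollary covers spinodal decomposition from the homogeneous state $u=0$. The rate in the theorem cannot be improved.

**Proposition 1.4.** *There is $c>0$ such that for every large $T$ there are arbitrarily large $\Lambda$ and data satisfying (1.4) with $\omega_T=0$ and $E(u(T))\ge c\Lambda/\log T$.*

The three results are proved in subsection 2.4.

**Remark 1.5.** Corollary 1.3 is one of the two inequalities in (1.3). We do not prove the opposite inequality for the same random data; the data in proposition 1.4 depend on $T$. The method has two further limitations. Roughness requires equal volume fractions of the two phases, and lemma 2.2 uses the exact form of the quartic potential.

**Notation 1.6.** We write $A\lesssim B$ or $A=O(B)$ for bounds with a universal constant, and $A\sim B$ if $A\lesssim B\lesssim A$. The letters $c,C$ denote positive universal constants. The time $T$ is always assumed to be large. We set $B_d(x):=(x-d,x+d)$ and $B_d:=B_d(0)$.

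### 1.2 Previous results in the literature

For the Allen–Cahn equation, Chen [C] described the generation, slow motion and annihilation of layers with the help of the maximum principle; see also [BK, ER, OR]. For the Cahn–Hilliard equation, slow motion of well-prepared data was established in [ABF, BH, BX, G2]. Poorly prepared data were treated in [SW], building on [OR, OW]. The $L^1$ relaxation theory for one and two layers in [OSW, BSW] was developed with collisions in mind. The initial instability of the homogeneous state was analyzed by Grant [G1]. Recent numerical work on the coarsening rate can be found in [HLL].

Rigorous coarsening estimates that are uniform in the system size go back to Kohn and Otto [KO]. Their method shows that a well-mixed system cannot coarsen too fast, but it does not show that coarsening occurs. We are not aware of an earlier estimate in the latter direction for (1.1) with random data. Reduced one-dimensional coarsening models are studied in [GM, HNV, Ei].

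Several of our tools have precedents.

- The formal link between coarsening and a negative diffusion coefficient of periodic patterns is developed by Politi and Misbah [PM].
- Eichenberg [Ei] reverses time to construct special solutions of a backward parabolic lattice model.
- A sign relation between flux and gradient is exploited in [CFP] for a related fourth order equation.
- The functions $p,q$ in (2.2) below are Miura transforms [Mi], and their nonnegativity is Modica's gradient bound [Mo].
- Section 4 combines the topological argument behind Sturm's theorem (see [A]) with Carleman's differential inequality for disjointly supported functions [Ca].

## 2 Method and proof of main result

We first state the three tools and then combine them in subsection 2.4. Their proofs are given in sections 3 and 4.

Let $n_0\ge30$ be a large universal integer, chosen in subsection 3.4. Set $\varepsilon:=1/(300n_0)$ and $\theta:=\varepsilon/2000$. We use the scales
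$$K:=\log T,\quad r:=T^\varepsilon,\quad\rho:=r^3,\quad R:=T^{1/2-\theta},\quad L:=T^{1/2},\quad b:=T^{-1/4}r^{-1/20}.\tag{2.1}$$
We also fix a time step $\tau\in[\rho^{n_0},2\rho^{n_0}]$ with $T/\tau\in\mathbb N$. Note that $\tau^9\le T^{1/8}$ and $r^{1/20}=T^{100\theta}$.

Fix an even probability density $k_1\in C_c^\infty(-1,1)$ that is nonincreasing in $|x|$. Let $k:=r^{-1}k_1(\cdot/r)$, and write $\bar f:=k*f$ for the spatial mollification.

Throughout, $u$ is a solution satisfying (1.4). In particular $\int_0^T\operatorname{avg}\mu_x^2\,dt\le K$. For a primitive $U_0$ of $u_0$ we set $U:=U_0+\int_0^t\mu_x\,ds$, so that $U_x=u$ and $U_t=\mu_x$.

### 2.1 Backward diffusion

Define
$$H:=G(u)-\tfrac12u_x^2,\qquad P:=H-\mu u,\qquad p:=1-u^2-u_x,\qquad q:=1-u^2+u_x.\tag{2.2}$$
Direct calculation gives
$$P_x=-u\mu_x,\qquad pq=2H,\qquad p_x=2up+\mu,\qquad q_x=-2uq-\mu.\tag{2.3}$$
In a steady state $\mu$ and $P$ are constant, and both vanish for a kink. We measure the force between layers and the local distance from equilibrium by
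$$\sigma:=\min\{1,|\mu|+|P|\}\qquad\text{and}\qquad\gamma(x,t):=\frac1T+\int_{B_{4r}(x)}|\mu_x|\,dy,$$
respectively. The first lemma says that $\bar\mu$ and $\bar u$ have opposite signs, up to dissipation and overshoot.

**Lemma 2.1 (Equation of state).** *The following hold at every point $(x,t)$.*

1. $\sup_{B_{4r}(x)}|\mu|\lesssim1+\gamma+|\bar u|^3$.
2. *If $|\bar u|\le2$, there is a number $\alpha$ with $\sigma\lesssim\alpha\lesssim K\sigma$ and*
$$|\bar\mu+\alpha\bar u|\lesssim\gamma+(|\bar u|-1)_+ .$$
3. *If $\frac78\le\bar u\le2$, then $G'(\bar u)-C\gamma\le\bar\mu\le G'(\max\{\bar u,1\})+C\gamma$.*

Since $\bar U_t=\bar\mu_x$, part 2 means that $\bar U_t\approx-(\alpha\bar U_x)_x$.

### 2.2 Control of the overshoot

Our substitute for the maximum principle is an exponential moment bound.

**Lemma 2.2.** *Let $\beta:=1+1/T$ and*
$$\mathcal I_\pm(x,t):=\int_x^\infty\exp\Big(\int_x^y(\pm u-\beta)\,dz\Big)dy .$$
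*Then $\operatorname{avg}\mathcal I_\pm\lesssim KT$ for $0\le t\le T$.*

It follows that a typical interval carries only logarithmically much excess mass.

**Lemma 2.3.** *For $0\le t\le T$ we have $\operatorname{avg}(|\bar u|^6\mathbf 1_{|\bar u|>2})\le1/T$. Moreover, there is a periodic set $\mathcal G$, whose complement has fraction $\lesssim K/T$, such that for $x_0\in\mathcal G$, $0\le t\le T$ and $x<y$ in $B_{2T}(x_0)$,*
$$\Big|\int_x^y\bar u\,dz\Big|\le y-x+CK,\qquad|\bar u(x,t)|\le1+\frac{CK}r,\qquad|\bar u_{xx}(x,t)|\lesssim r^{-2}.\tag{2.4}$$

We need a much stronger bound after integration in time.

**Proposition 2.4.** *For $x_0\in\mathcal G$,*
$$\int_0^T\!\!\int_{B_{T/2}(x_0)}(|\bar u|-1-b)_+^2\,dx\,dt\lesssim\frac{K^5}{r^{1/3}b}\Big(T+\int_0^T\!\!\int_{B_{2T}(x_0)}\mu_x^2\,dx\,dt\Big).$$

The factor $r^{-1/3}$ is essential. Without it, the resulting error would be as large as the excursions of a random walk on the scale $T^{1/2}$.

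### 2.3 Oscillation framework

The last tool concerns linear equations. If a solution of a backward diffusion equation oscillates initially and stays polynomially bounded, then a slowly varying coefficient must be small.

**Proposition 2.5.** *On $B_L\times[0,T)$, let $\alpha>0$ be smooth and let $\sigma$ be continuous with values in $[0,1]$, with $\sigma\lesssim\alpha\lesssim K(\sigma+b)$. Suppose that for some function $D\ge0$,*
$$|\sigma(x,t)-\sigma(y,t)|^2\lesssim(1+|x-y|)D(t)\quad\text{for }x,y\in B_{10KR},\qquad\int_0^TD\,dt\le K^2RT^\theta.\tag{2.5}$$
*Let $V$ be a smooth solution of*
$$V_t+(\alpha V_x)_x=0\qquad\text{with}\qquad\sup_t\int_{B_L}V^2\,dx\le T^3.$$
*Suppose that there are disjoint intervals $I_1<\dots<I_n$ in $(0,R)$ with $n\ge T^{11\theta}$ and $(-1)^i\int_{I_i}V(x,0)\,dx\ge T^{1/2}$. Then*
$$\frac1T\int_0^T\sigma(0,t)\,dt\lesssim K^2T^{-\theta/2}.$$

### 2.4 Proof of theorem 1.2, corollary 1.3 and proposition 1.4

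Besides the results above, we use two elementary facts from lemma 3.1.

*Proof of theorem 1.2.*

**Step 1.** We select typical points. Let $f:=\gamma+(|\bar u|-1-b)_+$. Call $x_0$ *typical* if it is $T$-rough, lies in $\mathcal G$, and satisfies
$$\int_0^T\!\!\int_{B_L(x_0)}f^2\le\frac{T^\theta K^6L}{r^{1/3}b},\qquad\int_0^T\!\!\int_{B_{11KR}(x_0)}\mu_x^2\le K^2RT^\theta.\tag{2.6}$$

Take a maximal $T/4$-separated subset $\{x_j\}$ of $\mathcal G\subset\mathbb R$. The intervals $B_{T/2}(x_j)$ cover $\mathcal G+B_L$, and the intervals $B_{2T}(x_j)$ have bounded overlap. We sum proposition 2.4 over $j$ and use $\int_0^T\operatorname{avg}\gamma^2\,dt\lesssim r^2K$ to obtain
$$\operatorname{avg}\Big(\mathbf 1_{\mathcal G+B_L}\int_0^Tf^2\,dt\Big)\lesssim\frac{K^6}{r^{1/3}b}.$$
By Fubini's theorem and Markov's inequality, the fraction of atypical points is at most $\omega_T+CT^{-\theta}$.

**Step 2.** We show that at a typical point, say $x_0=0$,
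$$\frac1T\int_0^T\sigma(0,t)\,dt\lesssim K^2T^{-\theta/2}.\tag{2.7}$$
There is a smooth function $\alpha$ on $[-L,L]\times[0,T]$ such that
$$c\sigma+b<\alpha<CK\sigma+3b,\qquad|g|<C(f+b),\qquad\text{where }g:=\bar\mu+\alpha\bar u.$$
Indeed, at each point we add $2b$ to the number from lemma 2.1. The constraints are open and convex in $\alpha$, so a partition of unity applies.

Let $Y$ solve
$$Y_t+\alpha Y_{xx}=g,\qquad Y=0\quad\text{for }t=T\text{ and for }x=\pm L.$$
This is a uniformly parabolic problem in reversed time. Split $g=g_1+g_2$ with $|g_1|\lesssim b$ and $|g_2|\lesssim f$, and split $Y=Y_1+Y_2$ accordingly. The maximum principle gives $|Y_1|\lesssim bT$. Testing with the second derivative gives
$$\sup_t\int_{B_L}Y_{j,x}^2\,dx\le\int_0^T\!\!\int_{B_L}\frac{g_j^2}{\alpha}\,dx\,dt,\qquad j=1,2.\tag{2.8}$$
By (2.6), this implies
$$|Y_2|^2\lesssim T^\theta K^6r^{-1/3}b^{-2}L^2=T^{3/2+\theta}K^6r^{-7/30}.$$
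Altogether
$$|Y|\lesssim T^{3/4}r^{-1/20}=T^{3/4-100\theta}.\tag{2.9}$$

Let $U_0$ be the primitive from definition 1.1 and set $V:=\bar U-Y_x$. Then $V_t+(\alpha V_x)_x=0$. By (2.9) and $|\bar U_0-U_0|\le r$,
$$(-1)^i\int_{I_i}V(x,0)\,dx\ge T^{3/4-50\theta}-CT^{3/4-100\theta}-rR\ge T^{1/2}.$$
Since $U_0$ vanishes somewhere in $(0,R)$, we have $|\bar U_0|\lesssim L$ on $B_L$. Also $|\bar U_t|=|\bar\mu_x|\le f$. Together with (2.6) and (2.8), these bounds give $\int_{B_L}V^2\le T^3$. Finally, (2.5) holds for $D:=\int_{B_{11KR}}\mu_x^2$ by lemma 3.1(4). Proposition 2.5 now yields (2.7).

Steps 1 and 2 prove (1.6).

**Step 3.** We convert (2.7) into a bound on the energy. Let
$$\mathcal A:=\{(x,t):\sigma+\gamma\le T^{-\theta/6}\}.$$
By steps 1 and 2 and Markov's inequality, the complement of $\mathcal A$ has fraction at most $\omega_T+CT^{-\theta/6}$ in $(0,\Lambda)\times(0,T)$.

Let $d:=\theta K/(24C_0)$, with $C_0$ from lemma 3.1(6). If $(x,t)\in\mathcal A$, then $|\mu|+|H|\lesssim T^{-\theta/6}$ on $B_{2K}(x)$. By lemma 3.1(6), $u$ is within $CT^{-\theta/24}$ of a pure phase or a kink in $C^1(B_d(x))$. Hence $\int_{B_d(x)}e\lesssim1$.

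At all other points, lemmas 2.1(1) and 3.1(3) give $e\lesssim1+\gamma(x,t)^2+|\bar u(x,t)|^6$ on $B_d(x)$. Using the monotonicity of $E$ and lemma 2.3, we conclude
$$\frac{E(u(T))}\Lambda\le\frac1T\int_0^T\operatorname{avg}\Big(\frac1{2d}\int_{B_d(\cdot)}e\Big)dt\lesssim\frac1d+\omega_T+T^{-\theta/6}+\frac{r^2K}T .$$
This is (1.5). ∎

*Proof of corollary 1.3.* In this proof constants may depend on $\eta$ and the law of $\xi_1$. Condition (1.4) holds for large $T$. It therefore suffices to show that a given point $x$ is $T$-rough with probability at least $1-CT^{-2\theta}$.

Since $T\le\Lambda^2$, the variables that determine $u_0$ on $(x,x+R)$ are independent. Let
$$h:=\lfloor T^{1/2-27\theta}\rfloor,\qquad m:=\lfloor T^{26\theta}\rfloor-1.$$
For $0\le j\le m$, let $S_j$ be the mean of a primitive $U_0$ over $(x+jh,x+(j+1)h)$.

The increment $\Delta_j:=S_{j+1}-S_j$ is the integral of $u_0$ against a hat function of height $1$ and base $2h$. Thus $\mathbb E\Delta_j^2\sim h$ and $\mathbb E\Delta_j^4\lesssim h^2$. The Paley–Zygmund inequality gives $\mathbb P(|\Delta_j|\ge3c\sqrt h)\ge2c$ for some $c>0$. Increments whose indices differ by at least three are independent. By Chebyshev's inequality, with probability at least $1-C/m$, at least $cm$ increments have modulus at least $3c\sqrt h$.

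Up to a bounded error, $U_0$ is a multiple of the partial sums of the $\xi_j$. By Kolmogorov's inequality, its oscillation on $(x,x+R)$ is at most $T^\theta\sqrt{mh}$ with probability at least $1-CT^{-2\theta}$.

Suppose that both events occur. Each large increment crosses the band $[z-c\sqrt h,z+c\sqrt h]$ for a set of levels $z$ of measure at least $c\sqrt h$. Averaging over $z$, we find a band that is crossed $\gtrsim\sqrt m\,T^{-\theta}\sim T^{12\theta}$ times. The integrals of $U_0-z$ therefore alternate in sign along that many blocks, with modulus at least $ch^{3/2}>T^{3/4-50\theta}$. ∎

*Proof of proposition 1.4.* We use the energy method of [BK, G2]. Let $\ell:=C_1K$ with $C_1$ large, and let $m:=\lceil T^{1/2-13\theta}/\ell\rceil$. Consider the $\pm1$-valued function with $m$ pairs of domains of lengths $(2\ell,\ell)$, followed by $m$ pairs of lengths $(\ell,2\ell)$. It has period $\Lambda=6m\ell$ and $4m$ jumps per period.

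Replace each jump by an odd, smoothly truncated kink. This gives $u_0$ with $|u_0|\le1$ and $E(u_0)\le4m(\frac43+Ce^{-c\ell})$. Up to $O(\ell)$, its primitive is a zigzag with period $\Lambda\sim T^{1/2-13\theta}$ and slopes $\pm\frac13$. Hence every point is $T$-rough.

As long as $\|U(t)-U_0\|_{L^2(0,\Lambda)}\le1$, the function $u(t)$ has a zero within distance $C$ of each jump. The minimal energy between two zeros at distance at least $\ell/2$ is at least $\frac43-Ce^{-c\ell}$; see [G2, OR]. For such times $t\le T$,
$$\|U(t)-U_0\|_{L^2(0,\Lambda)}^2\le t\big(E(u_0)-E(u(t))\big)\le CTme^{-c\ell}\le\tfrac12$$
if $C_1$ is large. By continuity this persists up to time $T$, so $E(u(T))\ge4m\sim\Lambda/K$. The same solution lives on every torus whose length is a multiple of $\Lambda$. ∎

## 3 Auxiliary proofs

### 3.1 Preliminary lemmas

In this subsection and the next, time is fixed. We use the symmetries $x\mapsto-x$ and $(u,\mu)\mapsto(-u,-\mu)$. Each of them exchanges $p$ and $q$.

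**Lemma 3.1.** *Let $d\ge1$, $a\ge\frac34$ and $\nu\ge1/T$.*

1. *If $\mu\le G'(a)$ on $B_d(x)$, then $u(x)\le a+Ce^{-d}$.*
2. *If $u\ge\frac34$ and $\mu\ge G'(a)$ on $B_d(x)$, then $u(x)\ge a-2ae^{-d}$.*
3. *If $|\mu|\le\nu$ on $B_2(x)$, then $|u(x)|\lesssim1+\nu^{1/3}$ and $|u_x(x)|\lesssim1+\nu$.*
4. *For every interval $I$, we have $\operatorname{osc}_I\sigma\lesssim\int_{I+B_2}|\mu_x|$.*
5. *If $|\mu|\le\nu$ on $B_{2K}(x)$, then $H(x)\ge-2\nu(1-u(x)^2)-2\nu^2$.*
6. *Suppose $|\mu|+|H|\le\nu\le1$ on $B_{2K}(x)$ and $d\le K$. Then there is a function $\mathsf v$ of the form $\pm1$ or $\pm\tanh(\cdot-z)$ with*
$$\|u-\mathsf v\|_{C^1(B_d(x))}\lesssim e^{C_0d}\nu^{1/2},$$
*where $C_0\ge1$ is a numerical constant. If $|u(x)|\le\frac12$, one can take $\mathsf v(x)=u(x)$ and replace $\nu^{1/2}$ by $\nu$.*

*Proof.* Let $x=0$, and note that $G''\ge1$ on $[\frac34,\infty)$.

(1) Where $w:=u-a$ is positive, $w''\ge w+2w^3$. Compare with the supersolution $1/\sinh(d+y)+1/\sinh(d-y)$.

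(2) Where $w:=a-u$ is positive, $w''\ge w$. Compare with $a\cosh y/\cosh d$.

(3) Part (1) and its symmetric version bound $u$ on $B_1$. The equation then bounds $u_{xx}$, and interpolation bounds $u_x$.

(4) We may assume that the integral is at most $1$. Either $|\mu|\ge1$ on $I$, so that $\sigma=1$ there, or $|\mu|\le2$ on $I+B_2$. In the second case use (3) and $P_x=-u\mu_x$.

(5) We claim that $p(0),q(0)\ge-2\nu$. By symmetry it suffices to consider $p$ in the case $u(0)\ge0$. Suppose that $p(0)<-2\nu$, and normalize $U(0)=0$. As long as $p<0$ on $[0,y]$, we have $u\ge\tanh$ there, and so
$$(e^{-2U}p)_x=e^{-2U}\mu\le\nu\cosh^{-2}.$$
Hence $p(y)\le-\nu\cosh^2y$ on $[0,K]$. At $y=K$ this contradicts (3). The assertion now follows by expanding $(p+2\nu)(q+2\nu)\ge0$.

(6) By (1), $|u(0)|\le1+C\nu$. Moreover $u_x^2=(1-u^2)^2-2H$. Thus the Cauchy data of $u$ at $0$ are within $C\nu^{1/2}$, respectively $C\nu$, of those of some $\mathsf v$. Apply Gronwall's inequality. ∎

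We also need the periodic solutions of $\mathsf v''=G'(\mathsf v)$. If $|\mathsf v|<1$ and $G(\mathsf v)-\frac12\mathsf v_x^2=h\in(0,\frac12]$, then $\mathsf v(\cdot+\ell(h))=-\mathsf v$, where
$$\ell(h)=2\int_0^{\pi/2}\big(\cos^2s+\sqrt{2h}\,(1+\sin^2s)\big)^{-1/2}ds .$$
This formula gives
$$\ell(h)=\tfrac12\log(1/h)+O(1),\qquad|\ell'(h)|\lesssim1/h.\tag{3.1}$$

### 3.2 The equation of state

*Proof of lemma 2.1.* Let $x=0$. The quantities $\sigma,\gamma,\bar u,\bar\mu$ and all convolutions are evaluated at $0$. Put $\mu_0:=\mu(0)$ and $\nu:=|\mu_0|+\gamma$, so that $|\mu|\le\nu$ on $B_{4r}$.

Wherever $p,q>0$, we set $\Theta:=\log(p/q)$. By (2.3),
$$4u=\Theta_x-\mu\Big(\frac1p+\frac1q\Big),\qquad\frac1p+\frac1q=\frac{1-u^2}H.\tag{3.2}$$
This identity is the source of the sign in part 2.

**Step 1: Proof of part 1.** By symmetry we may assume $\mu_0\ge\max\{1,2\gamma\}$. By lemma 3.1, $-2\le u\lesssim\mu_0^{1/3}$ on $B_r$. Hence $G'(u)\lesssim1+\mu_0^{2/3}(u+2)$ there, and
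$$\mu_0/2\le\bar\mu=k*G'(u)-k''*u\lesssim\mu_0^{2/3}(1+|\bar u|).$$
Thus $\mu_0\lesssim1+|\bar u|^3$.

**Step 2: Nearly periodic states.** Suppose that $\nu\le c_1\sigma$ for a small constant $c_1$. We claim that $p,q>0$ on $B_{3r}$ and
$$|\bar u|\lesssim\frac\nu\sigma,\qquad|k'*\Theta|\lesssim\frac{K\nu}{r\sigma}.\tag{3.3}$$

On $B_{3r}$ the functions $u$ and $u_x$ are bounded, and $|H-P(0)|\lesssim\nu$. Also $|P(0)|\sim\sigma$. Lemma 3.1(5) excludes $P(0)<0$, so $H\sim\sigma$ on $B_{3r}$. Since $|u|\le1+C\nu$ and $G(u)\ge H$, we obtain $|u|<1$. Consequently $p,q>0$ and $|\Theta|\lesssim K$.

Let $\ell:=\ell(H(0))\lesssim K$. For $y\in B_{2r}$, compare $u$ with the solution $\mathsf v$ of $\mathsf v''=G'(\mathsf v)$ that has the same Cauchy data at $y$. Since $|G''|\le4$ on $[-1,1]$, the two sets of Cauchy data at $y+\ell$ differ by $O(\nu e^{2\ell})$. By (3.1), both this error and $\ell(H(y))-\ell$ are $O(\nu/\sigma)$. Therefore
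$$|u(y+\ell)+u(y)|+|u_x(y+\ell)+u_x(y)|\lesssim\nu/\sigma.\tag{3.4}$$

In particular, every interval of length $\ell$ in $B_{2r}$ contains a point $y$ with $|u(y)|\le\frac14$. At such a point one of $p,q$ is at least $\frac34$, say $q$. Then $p(y+\ell)=q(y)+O(\nu/\sigma)$, and so
$$\Theta(y)+\Theta(y+\ell)=\log\frac{H(y)}{H(y+\ell)}+2\log\frac{p(y+\ell)}{q(y)}=O(\nu/\sigma).$$
By (3.2) and (3.4), the derivative of $\Theta+\Theta(\cdot+\ell)$ is $O(\nu/\sigma)$. Hence this function is $O(K\nu/\sigma)$ on all of $B_{2r}$.

Let $\mathsf S$ denote the shift by $\ell$. If $|\phi+\mathsf S\phi|\le\epsilon$ on $B_{2r}$, then for fixed $j$,
$$\phi=2^{-j}(1-\mathsf S)^j\phi+O(j\epsilon)\quad\text{on }B_r.$$
Moving the differences onto $k$ or $k'$ produces a kernel of $L^1$ norm at most $C_j(\ell/r)^j$. We fix $j>3/\varepsilon$, so that this norm is at most $T^{-3}$. Taking $\phi=u$ and $\phi=\Theta$ proves (3.3), because $\nu/\sigma\ge1/T$.

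**Step 3: Small chemical potential.** From now on let $|\bar u|\le2$. If $|\mu_0|\le2\gamma$, we take $\alpha:=\sigma$. Either $\sigma\lesssim\gamma$ or (3.3) applies. In both cases $|\bar\mu|+\sigma|\bar u|\lesssim\gamma$, which proves part 2.

**Step 4: Signed chemical potential.** By symmetry it remains to consider $\mu_0\ge2\gamma$. Then $\mu\sim\mu_0$ on $B_{4r}$, and $\mu_0\lesssim1$ by step 1. Thus $u,p,q$ are bounded on $B_{4r-2}$, and $|\mu|+|H|\lesssim\sigma$ there. Integrating (2.3) within this interval gives
$$\begin{aligned}u\ge\tfrac12\ \text{ on }[y-2K,y]\quad&\Rightarrow\quad-q(y)\sim\mu_0,\\ u\le-\tfrac12\ \text{ on }[y-2K,y]\quad&\Rightarrow\quad p(y)\sim\mu_0.\end{aligned}\tag{3.5}$$

*Case (a): $p$ or $q$ is nonpositive at some $y_0\in B_{2r}$.* By reflection, assume $p(y_0)\le0$. Since $e^{-2U}p$ is increasing, $u_x>1-u^2$ on $(-4r,y_0)$.

Suppose that $u(y)<\frac34$ for some $y\in(-3r,y_0]$. Comparison with a kink gives $u\le-\frac12$ on $(-4r,y-2]$. Then (3.5) gives $p(y-2)>0$, a contradiction. Hence $u\ge\frac34$ on $(-3r,y_0]$. Now (3.5) gives $q(y_0)<0$, and the reflected argument shows that $u\ge\frac34$ on all of $B_{3r}$.

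By (3.5), $|H(0)|\lesssim\mu_0$, so $\sigma\lesssim\mu_0$. Lemma 3.1(2) with $G'(a)=\inf_{B_{4r}}\mu$ yields
$$\bar\mu\le G'(\bar u)+C\gamma,\qquad\mu_0\lesssim\gamma+(\bar u-1)_+ .\tag{3.6}$$
Part 2 follows with $\alpha:=\sigma$.

*Case (b): $p,q>0$ on $B_{2r}$.* Then $|u|<1$ and $|u_x|<1$ there. Integrating (2.3) over unit intervals gives $p,q\gtrsim\mu_0$ on $B_r$, so that $|\Theta|\lesssim K$.

Every interval of length $3K$ in $B_r$ contains a set of measure $\gtrsim1$ on which $1/p+1/q\gtrsim1/\sigma$. If $|u|\le\frac12$ somewhere in the interval, this follows from (3.2); otherwise it follows from (3.5). Mollifying (3.2), we obtain
$$-4\bar u\ge\frac{c\mu_0}{K\sigma}-|k'*\Theta|.$$
The bounds (3.3) hold here in any case: by step 2 if $\nu\le c_1\sigma$, and trivially otherwise. Since $\nu\sim\mu_0$,
$$\frac{\mu_0}{K\sigma}\lesssim-\bar u\lesssim\frac{\mu_0}\sigma .$$
Part 2 follows with $\alpha:=-\bar\mu/\bar u$.

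**Step 5: Proof of part 3.** The lower bound follows from lemma 3.1(1) with $G'(a)=\max\{\sup_{B_{4r}}\mu,\,G'(\frac34)\}$. The upper bound is trivial if $\mu_0\le2\gamma$. Otherwise we are in case (a), because $\bar u>0$, and (3.6) applies. ∎

### 3.3 Exponential moments

*Proof of lemma 2.2.* By symmetry we consider $\mathcal I_+$. Let $\phi:=e^{-U}$ and $\psi:=e^U$. From $\mu=p_x-2up$ and $u^2+u_x=1-p$ we find
$$\phi\mu_x=(\phi p)_{xx}-\phi p(1-p).$$
Together with the symmetric formula, this gives the exact identities
$$\phi_t=-(\phi p)_{xx}+\phi p-\phi p^2,\qquad\psi_t=-(\psi q)_{xx}+\psi q-\psi q^2.\tag{3.7}$$

Since $|\operatorname{avg}u|\le1<\beta$, the integrals
$$\Psi(x):=\int_x^\infty\psi(y)e^{-\beta(y-x)}dy,\qquad\Phi(x):=\int_{-\infty}^x\phi(y)e^{-\beta(x-y)}dy$$
converge. They satisfy
$$\Psi_{xx}=\beta^2\Psi-(\beta+u)\psi,\qquad\Phi_{xx}=\beta^2\Phi-(\beta+u)\phi .$$
The products $\phi\Psi=\mathcal I_+$ and $\psi\Phi$ are periodic and have the same average. Integrating by parts over a period, we obtain
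$$\begin{aligned}\frac d{dt}\operatorname{avg}\mathcal I_+&=\operatorname{avg}(\phi_t\Psi+\psi_t\Phi)\\&=\operatorname{avg}\Big(\phi\Psi\big((1-\beta^2)p-p^2\big)+\psi\Phi\big((1-\beta^2)q-q^2\big)+2(\beta+u)(1-u^2)\Big)\\&\le CT^{-2}\operatorname{avg}\mathcal I_++C\big(1+E(u)/\Lambda\big).\end{aligned}$$
Since $\mathcal I_+\le T$ at time zero, the claim follows. ∎

*Proof of lemma 2.3.* The function $\kappa:=-k'/k(0)$ is a probability density on $(0,r)$ with $\kappa\le1$, and
$$\frac{\pm\bar u(x)-\beta}{k(0)}=\int_0^r\!\!\int_0^r\kappa(s)\kappa(s')\int_{x-s'}^{x+s}(\pm u-\beta)\,dz\,ds\,ds'.$$
Jensen's inequality and lemma 2.2 give $\operatorname{avg}\exp((|\bar u|-\beta)/k(0))\lesssim KT$. Since $k(0)\sim1/r$, the first claim follows.

Let $\mathcal G$ be the set of $x_0$ such that
$$\int_0^T\!\!\int_{B_{3T}(x_0)}(\mathcal I_++\mathcal I_-+e+\mu_x^2)\,dx\,dt\le T^4.$$
Its complement has fraction $\lesssim K/T$ by Markov's inequality.

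Let $x_0\in\mathcal G$ and $t\in[0,T]$. Choose $s\in[0,T]$ with $|s-t|\le T^{-4}$ at which the spatial integral is at most $T^8$. At time $s$ we have $|u|\lesssim T^4$ on $B_{3T}(x_0)$. So $\int_x^y(\pm u-\beta)$ changes by $O(1)$ when $x$ and $y$ move outward by at most $T^{-4}$. The bound on $\mathcal I_\pm$ therefore implies
$$\Big|\int_x^yu(z,s)\,dz\Big|\le y-x+CK\qquad\text{for }x<y\text{ in }B_{5T/2}(x_0).$$
This gives (2.4) at time $s$. For the second bound use the formula above, and for the third use $\bar u_{xx}=k'''*U$. Finally, $\|U(t)-U(s)\|_{L^2(B_{3T}(x_0))}\le1$, so (2.4) also holds at time $t$. ∎

### 3.4 The chemical potential near a layer

Overshoot is fed by the chemical potential at the edges of a domain. The next lemma bounds this potential by a *small* multiple of the local flux.

**Lemma 3.2.** *Let $S$ be a time interval of length $\tau$, and let $1/T\le\delta\le\tau^{-4}$. Suppose that*
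$$\frac1\tau\int_S\int_{B_\rho}\mu_x^2\,dx\,dt\le\delta^2\qquad\text{and}\qquad\tau\delta\le1-\bar u(0,t)\lesssim(K/r)^{2/3}\quad\text{for }t\in S.$$
*Then*
$$\frac1\tau\int_S\bar\mu(0,t)\,dt\lesssim K^2r^{-1/6}\delta.$$

*Proof.* We may assume that the left-hand side is nonnegative.

**Step 1: Two good times.** Let
$$\Gamma(t):=\frac1T+\int_{B_\rho}|\mu_x|\,dx,\qquad\nu(t):=\Gamma(t)+|\bar\mu(0,t)|.$$
Then $|\mu|\le\nu\lesssim1+\Gamma$ on $B_\rho$, and the mean of $\Gamma^2$ over $S$ is $\lesssim\rho\delta^2$. Lemma 2.1(3) gives $\bar\mu(0,t)\le C\Gamma(t)$. Since $\bar\mu(0,\cdot)$ has nonnegative mean, the mean of $\nu$ is $\lesssim\rho^{1/2}\delta$.

Choose $t_0$ in the first and $t_1$ in the last subinterval of $S$ of length $\rho^{-2}\tau$ such that $\nu(t_i)\lesssim\rho^{5/2}\delta$. Times outside $[t_0,t_1]$ contribute at most $C\rho^{-1/2}\delta$ to the mean of $\bar\mu(0,\cdot)$. From now on, $\langle\cdot\rangle$ denotes the mean over $[t_0,t_1]$. We set
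$$v:=u(t_0),\qquad M:=\langle\mu\rangle,\qquad J:=M_x,\qquad\Pi:=\langle P\rangle .$$
It suffices to bound $\bar M(0)$ from above.

By lemma 2.1(2), $\sigma(0,t_i)\lesssim\nu(t_i)$. Hence
$$|\mu|+|H|\le\rho^3\delta\qquad\text{on }B_{\rho-2}\text{ at times }t_0,t_1.\tag{3.8}$$
For $t\in S$ we have
$$\|U(t)-U(t_0)\|_{L^2(B_\rho)}\le\tau\delta.\tag{3.9}$$
If $\Gamma(t)\le1$, then $u(t)-v$ is $C$-Lipschitz on $B_{\rho-2}$, and interpolation bounds it by $C(\tau\delta)^{2/5}\le1/\tau$ on $B_{\rho-3}$. Using $\bar\mu=k*G'(u)-k''*u$, we conclude
$$\|u(t)-v\|_{L^\infty(B_{\rho-3})}+\nu(t)\lesssim\zeta(t):=\tau^{-1}+\Gamma(t).$$
For $\Gamma(t)\ge1$ this follows from lemma 3.1(3). Quadratic terms are thus negligible:
$$\langle\nu^2\rangle\lesssim\langle\nu\zeta\rangle\lesssim\rho^{1/2}\delta/\tau+\rho\delta^2\le\rho^{-20}\delta.\tag{3.10}$$
In particular, on $B_{\rho-3}$ and up to errors $O(\rho^{-20}\delta)$,
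$$\Pi(y)-\Pi(x)=-\int_x^yvJ\,dz,\qquad\langle H\rangle=\Pi+Mv.\tag{3.11}$$

**Step 2: The shape of the flux.** Let $A:=10\log\rho$. We apply lemma 3.1(6) with $d=5A$ to (3.8). We fix $n_0$, depending only on $C_0$, so large that the two error bounds in that lemma are at most $\rho^{-20}$ and $\rho^{-20}\tau\delta$, respectively.

Let $\dots<z_j<z_{j+1}<\dots$ be the zeros of $v$ in $B_{0.9\rho}$. They are at least $5A$ apart. With $\vartheta_j:=\tanh(\cdot-z_j)$ and signs $s_j=\pm1$, we have
$$v=s_j\vartheta_j+O(\rho^{-20}\tau\delta)\qquad\text{on }B_A(z_j).$$
Call a point of $B_{0.9\rho}$ a *bulk point* if its distance from all zeros of $v$ is at least $A$. At bulk points, $|v|=1+O(\rho^{-20})$.

There is a zero in $B_{2r}$, which we label $z_0$. Otherwise $v\ge\frac34$ on $B_{3r/2}$, and lemma 3.1(2) would give $1-\bar v(0)\lesssim\rho^3\delta$, contrary to the hypothesis.

The function $u(t_1)$ has the same representation on $B_A(z_j)$, with a shifted kink. By (3.9), the shift is $O(\tau\delta)$. Hence $w:=u(t_1)-v$ satisfies
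$$w=c_j\vartheta_j'+O(\rho^{-20}\tau\delta)\quad\text{on }B_A(z_j),\qquad|c_j|\lesssim\tau\delta .$$
On the bulk, $w_{xx}=Ww+O(\rho^3\delta)$ with a coefficient $W\ge1$. The maximum principle gives $|w|\lesssim\rho^{-20}\tau\delta$ at the bulk points of $B_{0.8\rho}$.

Now $J_x=w/(t_1-t_0)$ and $\|J\|_{L^2(B_\rho)}\lesssim\delta$. Integrating, we find constants $a_j=O(\delta)$ such that, in $B_{0.7\rho}$ and up to errors $O(\rho^{-19}\delta)$,
$$-vJ=a_j\ \text{ on the bulk of }(z_j,z_{j+1}),\qquad s_jJ=a_{j-1}\frac{1-\vartheta_j}2-a_j\frac{1+\vartheta_j}2\ \text{ on }B_A(z_j).$$
The two outermost intervals are included in this notation. With (3.11) we obtain, up to errors $O(\rho^{-18}\delta)$,
$$\begin{aligned}\Pi(z_j+A)-\Pi(z_j-A)&=(A-1)(a_j+a_{j-1}),\\ s_j\big(M(z_j+A)-M(z_j-A)\big)&=-A(a_j-a_{j-1}).\end{aligned}\tag{3.12}$$

**Step 3: A minimum principle.** Let $N$ be the continuous function that is constant on each *plateau* $[z_j-1,z_j+1]$ and has slope $a_j$ between the plateaus at $z_j$ and $z_{j+1}$. By (3.11) and (3.12), its additive constant can be chosen so that
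$$\Pi=N+O(\rho^{-10}\delta)\qquad\text{at the bulk points of }B_{0.6\rho}.\tag{3.13}$$
By lemma 3.1(5) and (3.10), $\langle H\rangle\ge-C\rho^{-10}\delta$ at these points. We add this inequality at $z_j+A$ and $z_j-A$ and insert (3.11)–(3.13). For $z_j\in B_{\rho/2}$ the result is
$$2N(z_j)\ge a_j-a_{j-1}-C\rho^{-10}\delta.\tag{3.14}$$
So $N$ is almost nonnegative at its local minima.

Let $\mathsf d(x)$ be the length of the part of the interval between $z_0$ and $x$ that lies outside the plateaus. Since each bulk interval has length at least $A$, we have $\int_{B_{\rho/2}}|N'|\lesssim\rho^{1/2}\delta$. Also $\mathsf d(\pm\rho/2)\ge\rho/4$. For $\kappa:=C\rho^{-1/2}\delta$ with $C$ large, the minimum of $N+\kappa\mathsf d$ over $[-\rho/2,\rho/2]$ is therefore not attained at an endpoint.

The function $N+\kappa\mathsf d$ is constant on plateaus and affine between them, so it is minimized on an interior plateau. There $a_j\ge-\kappa$ and $a_{j-1}\le\kappa$. By (3.14), the minimum is at least $-2\kappa$. Hence
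$$\Pi\ge-Cr\kappa\ge-Cr^{-1/2}\delta\qquad\text{at the bulk points of }B_r.\tag{3.15}$$

**Step 4: Conclusion.** Let $\mathcal N$ be the set of points of $B_r$ within distance $2K$ of $\{v\le0\}$.

For $y\in B_r\setminus\mathcal N$ we claim that $H(y,t)\le G(u(y,t))\lesssim\nu(t)^2$. If $\Gamma(t)$ is below a small constant, then $u\ge\frac34$ on $B_K(y)$, and parts (1) and (2) of lemma 3.1 apply. Otherwise $\nu\gtrsim1$, and part (3) applies. By (3.10), (3.11) and (3.15),
$$M\le Cr^{-1/2}\delta\qquad\text{on }B_r\setminus\mathcal N.$$

It remains to estimate the weight of $\mathcal N$. Since $v\le1+C\rho^3\delta$, the hypothesis gives $\int k(1-v)_+\lesssim(K/r)^{2/3}$. Since $k\ge0$ and $|k''|\lesssim r^{-3}$, we have
$$k(y)\le2k(y')+CK^2r^{-3}\qquad\text{for }|y-y'|\le3K.$$
We apply this with $y'\in B_1(z_j)$, where $1-v\gtrsim1$, and sum over the $O(r)$ zeros in $B_{2r}$. This gives
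$$\int_{\mathcal N}k\lesssim K\int k(1-v)_++K^3r^{-2}\lesssim K^2r^{-2/3}.$$
In particular $B_r\setminus\mathcal N$ is nonempty. Because $\operatorname{osc}_{B_r}M\lesssim r^{1/2}\delta$, we arrive at
$$\bar M(0)\lesssim r^{-1/2}\delta+K^2r^{-2/3}r^{1/2}\delta\lesssim K^2r^{-1/6}\delta .\qquad∎$$

### 3.5 Overshoot estimate

*Proof of proposition 2.4.* Let $x_0=0$ and $\mathcal D:=\int_0^T\int_{B_{2T}}\mu_x^2$. By symmetry it suffices to estimate $(\bar u-1-b)_+$. We follow the $\dot H^{-1}$ distance of $\bar u$ from the functions bounded above by $1+b$. On $B_T$, set
$$\varphi:=1-\frac{|x|}T,\qquad Z:=\bar U-(1+b)x,\qquad\mathcal J:=\frac12\int\varphi\,(Z-Z^*)^2\,dx,$$
where $Z^*$ is the projection of $Z$ in $L^2(\varphi\,dx)$ onto the nonincreasing functions. Then $\mathcal J\ge0$ and $\mathcal J(0)=0$. We write $F:=Z_x=\bar u-1-b$.

**Step 1: The projection.** We use the classical description of $Z^*$; see [BBBB]. In the variable $\int^x\varphi$, it is the derivative of the least concave majorant of the primitive of $Z$. Let $\mathcal P$ be the open set where the majorant is strictly larger, and call its components *pools*. The function $Z^*$ is constant on each pool and equals $Z$ outside $\mathcal P$. Thus, almost everywhere,
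$$(Z-Z^*)_x=F\mathbf 1_{\mathcal P}\qquad\text{and}\qquad F\le0\text{ outside }\mathcal P.$$

For each $x$ in a pool, there are $x_1<x<x_2$ in the same pool with $Z(x_1)<Z^*(x)<Z(x_2)$. By (2.4), $Z$ increases by at most $CK$ over any interval. Hence
$$|Z-Z^*|\lesssim K.\tag{3.16}$$

Let $Q\subset B_T$ be an interval. The integral of $F$ vanishes over each pool compactly contained in $Q$, and at most two other pools meet $Q$. By (3.16),
$$\int_{\mathcal P\cap Q}|F|\le CK+2\int_QF_+ .\tag{3.17}$$

We also claim that
$$1-\bar u\lesssim(K/r)^{2/3}\qquad\text{on }\mathcal P.\tag{3.18}$$
By (2.4), $h:=1+CK/r-\bar u$ is nonnegative and bounded, with $|h_{xx}|\lesssim r^{-2}$. Therefore $\sqrt h$ is $C/r$-Lipschitz on $B_T$. Every pool contains a point with $F>0$, at which $h\le CK/r$. If $h(x)\ge8CK/r$ at a point $x$ of the pool, the pool consequently contains an interval of length $\gtrsim r\,h(x)^{1/2}$ on which $F\le-h(x)/8$. By (3.16), $r\,h(x)^{3/2}\lesssim K$. This proves (3.18).

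**Step 2: One time step.** Divide $[0,T]$ into steps $S=[t_-,t_+]$ of length $\tau$. Divide $B_T$ into cells $Q$ of length between $\rho/2$ and $\rho$. For each step and cell, set
$$\delta^2:=T^{-2}+\frac1\tau\int_S\int_{Q+B_\rho}\mu_x^2,\qquad\text{so that}\qquad\sum_{S,Q}\tau\delta^2\lesssim1+\mathcal D.$$
Since $\bar u_t=k'*\mu_x$, we have
$$|\bar u(x,t)-\bar u(x,t_+)|\le\tau\delta\qquad\text{on }Q\times S.\tag{3.19}$$

Let $m:=\frac1\tau\int_S\bar\mu\,dt-G'(1+b)$, and evaluate $Z,Z^*,F,\mathcal P$ at time $t_+$. We have $Z(t_+)-Z(t_-)=\tau m_x$. The squared distance from a convex set is convex, so
$$\frac{\mathcal J(t_+)-\mathcal J(t_-)}\tau\le\int\varphi(Z-Z^*)m_x=-\int_{\mathcal P}\varphi Fm-\int\varphi_x(Z-Z^*)m.\tag{3.20}$$

We claim that on $\mathcal P\cap Q$,
$$-Fm\le-F_+^2+C\tau^8\delta^2+|F|(\mathfrak e-b)_+,\qquad\mathfrak e:=CK^2r^{-1/6}\delta.\tag{3.21}$$
There are three cases.

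- If $\delta\ge\tau^{-4}$, use $|F|\lesssim1$ and $|m|\lesssim1+\rho^{1/2}\delta$, which follow from (2.4) and lemma 2.1(1).
- If $\delta\le\tau^{-4}$ and $\bar u(x,t_+)\ge1-\tau^2\delta$, then (3.19) and lemma 2.1(3) give $m=G'(1+b+F)-G'(1+b)+O(\tau^2\delta)$. Young's inequality yields $-Fm\le-F^2+C\tau^4\delta^2$.
- In the remaining case $F<0$. By (3.18) and (3.19), lemma 3.2 applies at $x$ and gives $m\le\mathfrak e-b$.

To integrate the last term of (3.21), we use (3.17) together with
$$(\mathfrak e-b)_+\le\min\{\mathfrak e^2/b,\delta\},\qquad\max_Q\varphi\le\varphi+\rho\delta\quad\text{on }Q.$$
Young's inequality then gives
$$\int_{\mathcal P\cap Q}\varphi|F|(\mathfrak e-b)_+\le\frac{CK\mathfrak e^2}b+\frac12\int_Q\varphi F_+^2+C\rho^2\delta^2.$$
Since $\tau^9\le T^{1/8}\le r^{-1/3}b^{-1}$, we obtain
$$-\int_{\mathcal P\cap Q}\varphi Fm\le-\frac12\int_Q\varphi F_+^2+\frac{CK^5}{r^{1/3}b}\,\delta^2 .$$

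**Step 3: Summation.** We multiply (3.20) by $\tau$ and sum over all steps. By (3.16) and lemma 2.1(1), the last term of (3.20) contributes at most
$$\frac{CK}T\int_0^T\!\!\int_{B_T}(1+\gamma^2)\lesssim KT+\mathcal D .$$
Consequently
$$\sum_S\tau\int\varphi F_+^2\lesssim\frac{K^5}{r^{1/3}b}(T+\mathcal D).$$
By (3.19), replacing the sum by a time integral costs only $C\rho\tau^2(1+\mathcal D)$. Since $\varphi\ge\frac12$ on $B_{T/2}$, the proof is complete. ∎

## 4 Oscillation proof

*Proof of proposition 2.5.*

**Step 1: Disjoint lobes.** Let $\Omega_i$ be the union of those components of $\{(-1)^iV>0\}\subset B_L\times[0,T)$ that meet $I_i\times\{0\}$. We claim that the sets $\Omega_i$ are pairwise disjoint.

Suppose not. Then for some $i<j$ of equal parity, say even, a simple arc in $\{V>0\}$ joins $I_i\times\{0\}$ to $I_j\times\{0\}$. We may assume that it meets $\{t=0\}$ only at its ends. Together with a segment of $\{t=0\}$, it bounds a compact region that contains a point of $I_{i+1}\times\{0\}$ at which $V<0$.

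For small $\epsilon>0$, the minimum of $V-\epsilon t$ over this region is attained off the arc. At that point $V_t\ge\epsilon$, $V_x=0$ and $V_{xx}\ge0$. This contradicts the equation.

**Step 2: Growth of a lobe.** Define
$$\chi:=(e^{-|x|/R}-T^{-10})_+,\qquad v_i:=|V|\mathbf 1_{\Omega_i},\qquad g_i:=\chi v_i,\qquad M_i(t):=\int g_i^2\,dx .$$
The functions $g_i$ are locally Lipschitz and vanish outside $B_{10KR}$. We have $M_i\le T^3$. The Cauchy–Schwarz inequality gives $M_i(0)\gtrsim T/R\ge T^{1/2}$.

Testing the equation with $(-1)^i\chi^2v_i$ yields
$$\frac12\frac{dM_i}{dt}=\int\alpha\,(g_{i,x}^2-\chi_x^2v_i^2)\,dx .$$
Let $t_i$ be the first time at which $M_i=1$, with $t_i:=T$ if there is none. Since $\chi_x^2\le2R^{-2}(\chi^2+T^{-20})$, we have for $t<t_i$
$$\frac12\frac d{dt}\log M_i\ge\mathcal Q_i-T^{-2},\qquad\mathcal Q_i:=\frac1{M_i}\int\alpha\Big(g_{i,x}^2-\frac2{R^2}g_i^2\Big)dx.\tag{4.1}$$

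**Step 3: Bounds on the growth rate.** Set $\lambda:=T^{-3\theta}$ and $w:=RT^{-8\theta}$. We use three notions.

- A time is *quiet* if $D(t)\le c\lambda^2/w$. For small $c$, (2.5) shows that $\sigma$ then oscillates by at most $\lambda$ on every subinterval of $B_{10KR}$ of length $w$. The other times have measure $\lesssim K^2R^2T^{-\theta}$.
- A time is *active* if $\sigma\ge\lambda$ on all of $B_{10KR}$.
- The index $i$ is *narrow* at time $t$ if $|\{g_i(\cdot,t)>0\}|\le w$. By step 1, at most $20KT^{8\theta}$ indices fail to be narrow at any given time.

We always have $\mathcal Q_i\ge-CKR^{-2}$.

Now let $t$ be quiet and $i$ narrow. Consider a component of $\{g_i(\cdot,t)>0\}$, and let $\sigma_*$ be the infimum of $\sigma$ on it. If $\sigma_*<\lambda$, then $\alpha\lesssim K\lambda$ on the component. If $\sigma_*\ge\lambda$, then $\sigma_*\lesssim\alpha\lesssim K\sigma_*$, and Poincaré's inequality on the component gives
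$$\int\alpha\Big(g_{i,x}^2-\frac2{R^2}g_i^2\Big)\ge\sigma_*\Big(\frac c{w^2}-\frac{CK}{R^2}\Big)\int g_i^2\gtrsim\frac\lambda{w^2}\int g_i^2 .$$
Summing over components, we find for quiet times and narrow indices
$$\mathcal Q_i\ge-\frac{CK\lambda}{R^2},\qquad\text{and}\qquad\mathcal Q_i\gtrsim\frac\lambda{w^2}\quad\text{if }t\text{ is active}.\tag{4.2}$$

**Step 4: Counting.** We add up the negative parts of the $\mathcal Q_i$. The contributions of non-quiet times, of quiet times with narrow indices, and of non-narrow indices give
$$\sum_i\int_0^{t_i}(\mathcal Q_i)_-\,dt\lesssim nK^3T^{-\theta}+nKT^{-\theta}+K^2T^{10\theta}\lesssim n.\tag{4.3}$$
By (4.1), each index with $t_i<T$ contributes $\gtrsim K$ to this sum. There are thus at most $Cn/K$ such indices. At every time, at least $n/2$ indices are therefore narrow and have $t_i=T$.

On the other hand, (4.1), (4.3) and $M_i\le T^3$ give
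$$\sum_i\int_0^{t_i}(\mathcal Q_i)_+\,dt\lesssim nK.$$
By (4.2), the set of times that are both quiet and active has measure $\lesssim Kw^2/\lambda=KT^{1-15\theta}$. Including the non-quiet times, the active times have measure $\lesssim K^2T^{1-3\theta}$.

At every other time, (2.5) gives $\sigma(0,t)\le\lambda+C(KRD(t))^{1/2}$. Since $\sigma\le1$, we conclude
$$\frac1T\int_0^T\sigma(0,t)\,dt\lesssim K^2T^{-3\theta}+\lambda+\Big(\frac{K^3R^2T^\theta}T\Big)^{1/2}\lesssim K^2T^{-\theta/2}.\qquad∎$$
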